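\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\def\la{\langle}
\def\ra{\rangle}
\newcommand\RR{{\mathbb R}}
\newcommand\TT{{\mathbb T}}
\newcommand\Sp{{\mathbb S}}
\newcommand\EE{{\mathbb E}}
\newcommand\cB{{\mathcal B}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cN{{\mathcal N}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\one{{\bf 1}}

\begin{document}
\title[A Prodi--Serrin criterion for the Boltzmann equation]
{A Prodi--Serrin criterion\\ for the spatially inhomogeneous\\ Boltzmann equation without angular cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q20, 35B65, 35B44, 76P05}
\keywords{Boltzmann equation, regularity criterion, compensated integrability.}

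\begin{abstract}
We study large solutions of the Boltzmann equation without angular cutoff on the three-dimensional torus. For hard potentials, we prove that a smooth solution stays bounded and away from vacuum as long as its collision frequency belongs to a scale critical space $L^q_tL^p_x$, $1/q+3/p=1$, with $p$ in an explicit range. Smoothness follows for all hard inverse power laws. No pointwise bound on the mass, energy, entropy or temperature is assumed. A variant covers soft and very soft potentials.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

We are concerned with the Cauchy problem
\begin{equation}\label{1.1}
\left\{
\begin{array}{l}
\partial_t f+v\cdot\nabla_x f=Q(f,f),\quad t>0,\ x\in\TT^3=\RR^3/\mathbb Z^3,\ v\in\RR^3,\\
f(0,x,v)=f_0(x,v)\ge 0,
\end{array}\right.
\end{equation}
for the Boltzmann equation. The collision operator is
\[
Q(g,f)=\int_{\RR^3}\int_{\Sp^2}B\,\{g(v_*')f(v')-g(v_*)f(v)\}\,d\sigma dv_*,
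\]
\[
v'=\frac{v+v_*}{2}+\frac{|v-v_*|}{2}\sigma,\qquad v_*'=\frac{v+v_*}{2}-\frac{|v-v_*|}{2}\sigma .
\]
With $\theta$ the angle between $v-v_*$ and $\sigma$, the cross section is supported in $0<\theta\le\pi/2$, where it satisfies
\begin{equation}\label{kernel}
B=|v-v_*|^\gamma b(\cos\theta),\qquad b(\cos\theta)\sim\theta^{-2-2s},\qquad -3<\gamma\le2,\quad 0<s<1 .
\end{equation}
Inverse power law forces correspond to $\gamma=1-4s$.

Our aim is to find out how little has to be known about a large solution in order to rule out a singularity. We work with the following class.

\begin{defi}\label{defi1}
A classical solution on $[0,T)$ is a function $0\le f\in C^\infty([0,T)\times\TT^3\times\RR^3)$ that satisfies \eqref{1.1}, and whose derivatives of all orders decrease rapidly in $v$, uniformly on $[0,T']\times\TT^3$ for each $T'<T$.
\end{defi}

Write $\la v\ra=(1+|v|^2)^{1/2}$. The mass density and the collision frequency are
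\[
\rho(t,x)=\int_{\RR^3}f\,dv,\qquad \nu(t,x)=\int_{\RR^3}\la v\ra^\gamma f\,dv .
\]
More generally, for $1\le m<\infty$ we put
\begin{equation}\label{Lambda}
\beta=\gamma+3-\frac3m,\qquad \Lambda(t,x)=\|\la v\ra^\beta f(t,x,\cdot)\|_{L^m(\RR^3)},
\end{equation}
so that $\Lambda=\nu$ when $m=1$. Finally, let
\begin{equation}\label{mu}
\mu=\max\{3,\,1+8s\}\quad\mbox{if }m\le4,\qquad \mu=3+8s\quad\mbox{if }m>4 .
\end{equation}

\begin{theo}\label{Theorem1}
Assume \eqref{kernel}. Let $f$ be a classical solution on $[0,T)$, $T<\infty$, with $\rho(0,x)>0$ for all $x$, and let
\begin{equation}\label{serrin}
\frac1q+\frac3p=1,\qquad 4\le p\le\infty .
\end{equation}

\noindent
{\em 1)} Suppose that $\gamma>0$ and $\gamma p>\max\{3,1+8s\}$. If
\begin{equation}\label{hyp1}
\int_0^T\|\nu(t)\|_{L^p(\TT^3)}^q\,dt<\infty,
\end{equation}
then
\begin{equation}\label{concl}
\inf_{[0,T)\times\TT^3}\rho>0,\qquad \sup_{[0,T)\times\TT^3\times\RR^3}\la v\ra^kf<\infty\quad\mbox{for every }k\ge0 .
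\end{equation}

\noindent
{\em 2)} For arbitrary $\gamma\in(-3,2]$, suppose that $\beta>0$ and $\beta p>\mu$. Then \eqref{concl} holds if
\begin{equation}\label{hyp2}
\int_0^T\|\Lambda(t)\|_{L^p(\TT^3)}^q\,dt<\infty .
\end{equation}

\noindent
In both cases, if $0\le\gamma+2s\le2$, then $f$ is $C^\infty$ up to and including the time $T$, and all its derivatives decrease rapidly in $v$, uniformly on $[0,T]\times\TT^3$.
\end{theo}

For the hard potentials that come from inverse power laws we have $s<1/4$, and part 1) applies whenever $p\ge4$ and $p>3/\gamma$. For instance, if $\gamma>3/4$, a singularity at time $T$ forces
\[
\int_0^T\!\!\int_{\TT^3}\nu^4\,dxdt=\infty .
\]
Once $f$ is smooth up to $T$, it can be continued by the local existence theorems of \cite{LLX} ($\gamma\ge0$) and \cite{HST2} ($\gamma<0$). When $\gamma+2s<0$, the bounds \eqref{concl} are enough for the continuation criterion of \cite{HST3}.

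The exponents reflect the two scalings of the equation in the whole space. The first is $f\mapsto\lambda f(\lambda t,\lambda x,v)$. It preserves the integrals \eqref{hyp1} and \eqref{hyp2} exactly when $1/q+3/p=1$. The criterion is therefore critical, like the Ladyzhenskaya--Prodi--Serrin condition for the Navier--Stokes equations \cite{serrin}, and it involves no smallness. The second is $f\mapsto\lambda^{3+\gamma}f(t,\lambda x,\lambda v)$. It multiplies the $L^p_xL^m_v$ norm by $\lambda^{\beta-3/p}$. Hence $\beta p>3$, which is our restriction when $s\le1/4$ and $m\le4$, says that the norm is subcritical for the concentration of velocities.

Let us place the result among earlier works. For spatially homogeneous solutions, Alexandre, Morimoto, Ukai, Xu and Yang \cite{AMUXY} proved that weak solutions with all moments become smooth when $\gamma>\max\{-2s,-1\}$, and Imbert, Silvestre and Villani \cite{ISV} excluded blow-up for very soft potentials. In that setting the mass, energy and entropy are controlled by their initial values. For \eqref{1.1} only their integrals in $x$ are controlled, and singularities have been constructed for very hard potentials \cite{BCGJVY,JSWZZ,blowup}. The central regularity result is the following conditional one.

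\begin{theo}[Imbert--Silvestre {\cite[Theorem 1.2]{IS}}]\label{IS}
Let $0\le\gamma+2s\le2$ and let $f$ be a classical solution on $[0,T)$. Suppose that $\inf\rho>0$ and that $\rho$, $\int|v|^2f\,dv$ and $\int f\log f\,dv$ are bounded above on $[0,T)\times\TT^3$. Then $\la v\ra^kD^\alpha_{t,x,v}f$ is bounded on $[\tau,T)\times\TT^3\times\RR^3$ for all $k$, $\alpha$ and $\tau>0$.
\end{theo}

\noindent(In \cite{IS} the angle ranges over $(0,\pi]$. The two conventions are equivalent, because $Q(f,f)$ depends only on $b(\cos\theta)+b(-\cos\theta)$.)

It is asked in \cite{IS} whether these hypotheses can be weakened. Henderson, Snelson and Tarfulea \cite{HST1} reduced the resulting continuation criterion to the upper bounds on mass and energy. Fern\'andez-Real, Ros-Oton and Weidner \cite{FRW} replaced the entropy bound by bounds on the pressure and on a higher moment. Golding, Henderson and Silvestre \cite{GHS} gave a criterion in terms of a weighted supremum of $f$. A time-integrated criterion for the Landau--Coulomb equation is in \cite{GH}, and Prodi--Serrin conditions for the homogeneous Landau equation are in \cite{ABDL}.

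As far as we know, every previous criterion for \eqref{1.1} with large data and without cutoff requires a bound in $L^\infty_x$. Theorem \ref{Theorem1} asks only for integrability in $(t,x)$, and for hard potentials it asks this of a single macroscopic quantity, which is smaller than the sum of the mass and energy densities. Its limits should also be stated. It is conditional, it concerns classical solutions, and it does not reach $3\le p<4$. For $\gamma\le0$ its hypothesis is not macroscopic.

The proof rests on one observation. Let $h$ be a power of $\la v\ra^kf$. The growth of $\int h$ is driven by the collisions of $h$ with particles of comparable speed. Where $h$ is concentrated near a plane in velocity space, these collisions are dominated by the dissipation. Elsewhere the tensor $\int h\,(1,v)\otimes(1,v)\,dv$ is nondegenerate. Its space-time divergence is controlled by the dissipation, so Serre's inequality \cite{serre1,serre2} bounds its smallest eigenvalue in $L^{4/3}_{t,x}$. This is dual to $\nu\in L^4_{t,x}$.

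Serre applied his inequality to the divergence-free mass-momentum tensor of $f$ itself. In one space dimension that estimate is essentially Bony's interaction estimate \cite{bony}, which underlies the large data theory with cutoff \cite{BCP}; see also \cite{zhu} for unconditional bounds for hard spheres in that dimension. Here the inequality is applied to a density that is not conserved, at every velocity scale, and with coefficients that are neither bounded above nor below.

We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ when both $a\lesssim b$ and $b\lesssim a$. We set $X=\partial_t+v\cdot\nabla_x$ and use the abbreviations $f'=f(v')$, $f_*=f(v_*)$.

Section \ref{s2} contains a weighted coercive estimate that needs no nondegeneracy of $f$. Section \ref{s3} combines a decomposition of the velocity space with compensated integrability. Weighted $L^n$ norms are propagated in Section \ref{s4}. In Section \ref{s5} we pass to $L^\infty$ and complete the proof of Theorem \ref{Theorem1}.

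\section{A weighted coercive estimate}\label{s2}

In this section $(t,x)$ is frozen and $0\le f\in\mathcal S(\RR^3)$. Singular angular integrals are limits of integrals over $\theta>\vartheta$ as $\vartheta\to0$. All identities are first written for the truncated integrals, and the bounds are uniform in $\vartheta$.

Put $r=|v-v_*|$, $c_\theta=\cos(\theta/2)$ and $s_\theta=\sin(\theta/2)$. Then
\[
v'=c_\theta^2v+s_\theta^2v_*+c_\theta s_\theta r e,\qquad d\sigma=\sin\theta\,d\theta\,de,
\]
where $e$ runs over the unit circle orthogonal to $v-v_*$. We denote the mean over $e$ by $\EE$. Since $|v'|^2=c_\theta^2|v|^2+s_\theta^2|v_*|^2+2c_\theta s_\theta r\,e\cdot v$ and $r|e\cdot v|\le|v\times v_*|$, we have
\begin{equation}\label{geom}
\begin{gathered}
|v'-v|=rs_\theta,\qquad |v'-v_*|=rc_\theta,\qquad \EE(v'-v)=-s_\theta^2(v-v_*),\\
\la v'\ra\le c_\theta\la v\ra+s_\theta\la v_*\ra .
\end{gathered}
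\end{equation}
For fixed $\theta$, polar coordinates about $v_*$ and about $v$ give the changes of variables of \cite{ADVW}:
\begin{equation}\label{cov}
\int r^\gamma\EE F'\,dv=c_\theta^{-3-\gamma}\int r^\gamma F\,dv,\qquad
\int r^\gamma\EE F'\,dv_*=s_\theta^{-3-\gamma}\int r^\gamma F_*\,dv_* .
\end{equation}
For $h\ge0$ and $A\ge1$ we define
\[
\cE(h)=\iiint Bf_*\big(\sqrt{h'}-\sqrt h\big)^2d\sigma dv_*dv,\qquad
\cN(h)=\iint r^\gamma f_*h\,dv_*dv ,
\]
and we let $\cN_A(h)$ be the part of $\cN(h)$ where $A^{-1}\le\la v\ra/\la v_*\ra\le A$.

The first lemma expresses the coercivity of $\cE$ along the spheres centered at $v_*$; compare \cite{he}.

\begin{lemm}\label{sphere}
For $P(v,v_*)\ge0$, put $[P]=\sup_{v_*,R}\|P(v_*+R\,\cdot,v_*)\|_{L^{1/s,\infty}(\Sp^2)}$. Then
\[
\iint r^\gamma f_*h\,P\,dv_*dv\lesssim[P]\,\big(\cE(h)+\cN(h)\big).
\]
In particular, this applies to $P=(r/\la v\ra)^{2s}$, for which $[P]\lesssim1$.
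\end{lemm}

\begin{proof}
Fix $v_*$ and $R$, and let $G(\omega)=\sqrt h(v_*+R\omega)$. For $v=v_*+R\omega$ we have $v'=v_*+Rc_\theta\omega'$. When $\omega$ and $e$ are uniformly distributed, $(\omega,\omega')$ has the rotation invariant law on pairs at angle $\theta/2$. Given $\omega'$, let $\tilde\omega$ be an independent copy of $\omega$. Comparing $G(\omega)$ and $G(\tilde\omega)$ with $\sqrt{h'}$, we see that the mean of $(G(\omega)-G(\tilde\omega))^2$ is at most four times the mean of $(\sqrt{h'}-\sqrt h)^2$.

The law of $(\omega,\tilde\omega)$ is rotation invariant, and $|\omega-\tilde\omega|=2s_\theta\sin(\psi/2)$ with $\psi$ uniform in $[0,\pi]$. For $\psi\ge\pi/3$, the image of $b\sin\theta\,d\theta$ under $\theta\mapsto y=2s_\theta\sin(\psi/2)$ dominates a multiple of $y^{-1-2s}dy$ on $(0,1/2)$. Hence
\[
\iint_{|\omega-\tilde\omega|<1/2}\frac{(G(\omega)-G(\tilde\omega))^2}{|\omega-\tilde\omega|^{2+2s}}\,d\omega d\tilde\omega
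\lesssim\iint b\,\big(\sqrt{h'}-\sqrt h\big)^2d\sigma d\omega .
\]
The embedding $H^s(\Sp^2)\subset L^{2/(1-s),2}(\Sp^2)$ of \cite{peetre} and H\"older's inequality in Lorentz spaces give $\int PG^2d\omega\lesssim[P]\|G\|^2_{H^s}$. We integrate against $f_*R^{2+\gamma}dR\,dv_*$ to conclude. The last assertion holds because a ball of radius $d$ covers a fraction $O(d^2/R^2)$ of a sphere of radius $R$.
\end{proof}

From here to the end of Section \ref{s4} we fix $n\ge2$ and $k\ge9$, and we put
\[
W=\la v\ra^k,\qquad g=Wf,\qquad h=g^n,\qquad \cE=\cE(h),\quad\cN=\cN(h).
\]
Constants may depend on $n$, $k$ and $B$, but not on $f$. For a bounded function $\phi(v)$, let
\[
J(\phi)=n\int\phi\,Wg^{n-1}Q(f,f)\,dv
=n\iiint Bf_*f\,\big(\phi'W'g'^{\,n-1}-\phi Wg^{n-1}\big).
\]
For a solution of \eqref{1.1} we have $J(\phi)=\int\phi\,Xh\,dv$.

\begin{prop}\label{coercive}
{\em 1)} There exist positive constants $c$, $C$, $A$ such that
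\begin{equation}\label{coer}
J(1)\le-c\,(\cE+\cN)+C\cN_A(h).
\end{equation}
{\em 2)} Let $0<\epsilon\le1$, $\phi\in C^2(\RR^3)$ and $0\le\alpha(v)\le1$. Suppose that
\begin{equation}\label{test}
(\epsilon\la v\ra)^i|\nabla^i\phi(w)|\le\alpha(v)\qquad\mbox{for }|w-v|\le\epsilon\la v\ra,\quad i=0,1,2 .
\end{equation}
Then, uniformly in $\epsilon$,
\begin{equation}\label{upper}
|J(\phi)|\lesssim\cE+\cN+\Pi,\qquad
\Pi=\iint r^\gamma f_*h\,\alpha\Big(\frac{r}{\epsilon\la v\ra}\Big)^{2s}dv_*dv .
\end{equation}
\end{prop}

\begin{proof}
Let $0<\eta\le1/2$ and $\theta_0=\eta^k\le\eta/4$. The superscripts $>$ and $<$ denote the contributions of $\theta>\theta_0$ and $\theta\le\theta_0$. Since $3+\gamma\le5$, H\"older's inequality and \eqref{cov} give, for each $\theta$ and each set $\mathcal O$ of pairs $(v,v_*)$,
\begin{equation}\label{holder}
\begin{aligned}
\iint_{\mathcal O}r^\gamma f_*g\,\EE g'^{\,n-1}&\le c_\theta^{-5}\Big(\iint_{\mathcal O}r^\gamma f_*h\Big)^{1/n}\cN^{1-1/n},\\
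\iint r^\gamma fg_*\,\EE g'^{\,n-1}&\le s_\theta^{-5}\cN .
\end{aligned}
\end{equation}

\smallskip\noindent
{\bf 1st step: large angles.} As $W'\lesssim W+W_*$, we get from \eqref{holder} that $|J^>(\phi)|\le C_\eta\cN$ when $|\phi|\le1$.

For $\phi=1$ we use \eqref{geom} more carefully. If $\la v\ra\ge A\la v_*\ra$, then $W'\le(c_\theta+A^{-1})^kW$. If $\la v_*\ra\ge A\la v\ra$, then $W'\le(s_\theta+A^{-1})^kW_*$. Otherwise $W'\le(2A)^kW$. Therefore
\begin{align*}
J^>(1)\le{}& n\,\cN\int_{\theta>\theta_0}b\,\Big\{\frac{(c_\theta+A^{-1})^k}{c_\theta^{5}}+\frac{(s_\theta+A^{-1})^k}{s_\theta^{5}}-1\Big\}d\sigma\\
&+C_{A,\eta}\,\cN_A(h)^{1/n}\cN^{1-1/n}.
\end{align*}
As $A\to\infty$, the expression in braces tends uniformly on $[\theta_0,\pi/2]$ to a limit that is at most $c_\theta^4+s_\theta^4-1=-\frac12\sin^2\theta$. With $A=A(\eta)$ large and Young's inequality, we obtain
\begin{equation}\label{large}
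J^>(1)\le-c_1\cN+C_\eta\cN_{A(\eta)}(h),
\end{equation}
where $c_1>0$ does not depend on $\eta$.

\smallskip\noindent
{\bf 2nd step: small angles, main term.} We write $J^<(\phi)=M(\phi)+nK(\phi)$, with
\[
M(\phi)=n\iiint^<Bf_*g\,(\phi'g'^{\,n-1}-\phi g^{n-1}),\qquad
K(\phi)=\iiint^<Bf_*f\,(W'-W)\phi'g'^{\,n-1}.
\]
Let $\Delta=\sqrt{h'}-\sqrt h$ and $\Gamma=(n-1)g'^{\,n}+g^n-ngg'^{\,n-1}$. The functions $\Gamma$ and $\Delta^2$ of $(g,g')$ are homogeneous of degree $n$. They vanish only for $g=g'$, and there to second order exactly. So $\Gamma\sim\Delta^2$. Moreover,
\[
M(\phi)=\iiint^<Bf_*\big\{-\Gamma\phi'+(n-1)(\phi'h'-\phi h)+h(\phi'-\phi)\big\}.
\]
By \eqref{cov}, the middle term is $O(\theta_0^{2-2s}\cN)$. Thus, for $|\phi|\le1$,
\begin{equation}\label{main}
M(1)\le-c_2\cE^<+C\theta_0^{2-2s}\cN,\qquad |M(\phi)|\lesssim\cE+\cN+\mathcal R(\phi),
\end{equation}
where
\[
\mathcal R(\phi)=\Big|\iiint^<Bf_*h(\phi'-\phi)\Big|+\iiint Bf_*h\,|\phi'-\phi|^2 .
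\]

\smallskip\noindent
{\bf 3rd step: small angles, commutator.} Let $\tau=rs_\theta/\la v\ra$, which does not depend on $e$. If $\tau>\eta$, then $r\le\la v\ra+\la v_*\ra$ and $s_\theta\le\eta/8$ imply $\la v\ra\le2s_\theta\la v_*\ra/\eta$. Hence $W$ and $W'$ are at most $(3s_\theta/\eta)^kW_*$. By \eqref{holder}, this region contributes $O(\eta^{-k}\theta_0^2\cN)=O(\eta^k\cN)$ to $K(\phi)$.

If $\tau\le\eta$, let $\varpi=W'/W-1$. Taylor's formula and \eqref{geom} give $|\varpi|\lesssim\t��$ and $|\EE\varpi|\lesssim\tau^2+\theta^2$. We write
\[
f(W'-W)\phi'g'^{\,n-1}=\varpi\phi h+\varpi(\phi'-\phi)h+\varpi\phi'g\,(g'^{\,n-1}-g^{n-1}),
\]
and we use $g|g'^{\,n-1}-g^{n-1}|\lesssim|\Delta|(\sqrt h+|\Delta|)$. By Lemma \ref{sphere},
\[
\iiint Bf_*h\,\tau^2\one_{\tau\le\eta}\lesssim\eta^{2-2s}\iint r^\gamma f_*h\Big(\frac r{\la v\ra}\Big)^{2s}\lesssim\eta^{2-2s}(\cE+\cN).
\]
The Cauchy--Schwarz inequality now yields, for $|\phi|\le1$,
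\begin{equation}\label{comm}
|K(\phi)|\lesssim\eta^{1-s}(\cE+\cN)+\mathcal R(\phi).
\end{equation}

\smallskip\noindent
{\bf 4th step: proof of 1).} Since $\mathcal R(1)=0$, the estimates \eqref{large}, \eqref{main} and \eqref{comm} give
\begin{equation}\label{two}
J(1)\le-c_2\cE^<-c_1\cN+C_0\eta^{1-s}(\cE+\cN)+C_\eta\cN_{A(\eta)}(h),
\end{equation}
with $c_1$, $c_2$, $C_0$ independent of $\eta$. We use this twice. By \eqref{cov} we have $\cE\le\cE^<+C_\eta\cN$. So a first choice of $\eta$ gives $J(1)\le-\frac12c_2\cE+C_1\cN$. Multiply this inequality by $\kappa=c_1/(2C_1)$ and add \eqref{two} with a second $\eta$, so small that $4C_0\eta^{1-s}\le\min\{c_1,\kappa c_2\}$. This proves \eqref{coer}.

\smallskip\noindent
{\bf 5th step: proof of 2).} Taking $\eta=1/2$ in the first three steps, we have $|J(\phi)|\lesssim\cE+\cN+\mathcal R(\phi)$. Put $\tau_\epsilon=|v'-v|/(\epsilon\la v\ra)$. Where $\tau_\epsilon\le1$, we get from \eqref{test} and \eqref{geom} that
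\[
|\EE(\phi'-\phi)|+|\phi'-\phi|^2\lesssim\alpha(\theta^2+\tau_\epsilon^2).
\]
This region contributes $O(\cN+\Pi)$ to $\mathcal R(\phi)$. Where $\tau_\epsilon>1$, both integrands are bounded by a multiple of
\[
Bf_*h(\alpha+\alpha')\le Bf_*(h\alpha+2h'\alpha'+2\Delta^2).
\]
The first term contributes $O(\Pi)$ and the last one $O(\cE)$. For the second, note that $\tau_\epsilon>1$ implies $|v'-v_*|\tan(\theta/2)=|v'-v|>\epsilon\la v'\ra/2$. By \eqref{cov}, it also contributes $O(\Pi)$.
\end{proof}

\section{Velocity decomposition and compensated integrability}\label{s3}

We shall use the following theorem. The divergence of a matrix field is taken row by row.

\begin{theo}[Serre \cite{serre1,serre2}]\label{Serre}
Let $S$ be an integrable, compactly supported field of positive semidefinite symmetric $4\times4$ matrices on $\RR^4$, such that $\operatorname{Div}S$ is a finite measure. Then
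\[
\int_{\RR^4}(\det S)^{1/3}\le C\,\|\operatorname{Div}S\|_{\mathcal M}^{4/3}.
\]
\end{theo}

Fix $0\le\chi\in C_0^\infty(\{|\xi|<1\})$ with $\chi=1$ on $[-\frac12,\frac12]^3$. For a cube $c\subset\RR^3$ with center $v_c$ and side $\ell_c$, put
\[
\xi=\frac{v-v_c}{\ell_c},\qquad \phi_{c,0}=\chi(\xi),\qquad \phi_{c,i}=\xi_i\chi(\xi)\quad(i=1,2,3).
\]
For a function $H(t,x,v)\ge0$, let $\lambda_c(t,x)$ be the smallest eigenvalue of
\[
S_c(t,x)=\int\chi(\xi)\,H\,(1,\xi)\otimes(1,\xi)\,dv .
\]
It is small when the restriction of $H$ to $c$ is concentrated near a plane.

\begin{lemm}\label{cube}
Let $I=[t_0,t_1]$ and $0\le H\in C^1(I\times\TT^3\times\RR^3)$. Put $M_c(t)=\iint\phi_{c,0}H\,dvdx$. Then
\[
\|\lambda_c\|_{L^{4/3}(I\times\TT^3)}\lesssim(1+\ell_c^{-1})^{3/4}\,\cB_c ,
\]
where
\[
\cB_c=M_c(t_0)+M_c(t_1)+\int_IM_c\,dt+\sum_{i=0}^3\int_I\int_{\TT^3}\Big|\int\phi_{c,i}\,XH\,dv\Big|\,dxdt .
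\]
\end{lemm}

\begin{proof}
Let $N=\lceil\ell_c\rceil$, and let $0\le\zeta\in C_0^\infty(\RR^3)$ equal $1$ on $[0,1]^3$. We apply Theorem \ref{Serre} to
\[
S(t,y)=\one_I(t)\,\zeta(\ell_cy/N)\,S_c(t,tv_c+\ell_cy).
\]
In the variables $(t,y)$ we have $X=\partial_t+\xi\cdot\nabla_y$. So the $i$-th row of $S_c$ has divergence $\int\phi_{c,i}XH\,dv$. The derivatives of the two cutoffs produce the other terms of $\cB_c$, because $\ell_c/N\le1$. Thus $\|\operatorname{Div}S\|_{\mathcal M}\lesssim(N/\ell_c)^3\cB_c$. On the other hand,
\[
\int(\det S)^{1/3}\ge(N/\ell_c)^3\int_I\int_{\TT^3}\lambda_c^{4/3}\,dxdt .
\]
It remains to note that $N/\ell_c\le1+\ell_c^{-1}$.
\end{proof}

For $V\in\{1,2,4,\dots\}$ and an integer $j\ge0$, let $\cC_{j,V}$ be the family of half-open dyadic cubes of side $2^{-j}V/8$ that meet the shell $\{V\le\la v\ra<2V\}$. Let $\cC_j$ be the disjoint union over $V$ of these families. We have $\la v\ra\sim V$ on the ball $B_c=B(v_c,2\ell_c)$, $c\in\cC_{j,V}$. For each $j$, these balls have bounded overlap, uniformly in $j$.

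In the next two lemmas $(t,x)$ is frozen again, and $\lambda_c$ is computed with $H=h$.

\begin{lemm}\label{decomp}
Let $A$ be as in Proposition \ref{coercive}. There are sets $c^*\subset\RR^3$, $c\in\cC_j$, independent of $f$ and with overlap bounded uniformly in $j$, such that for $0<\delta\le1/4$
\[
\cN_A(h)\lesssim\delta^s(\cE+\cN)+\delta^{-2}\sum_{j\ge0}2^{-j\beta}\sum_{c\in\cC_j}\Lambda_c\lambda_c,
\qquad \Lambda_c=\|\la v\ra^\beta f\|_{L^m(c^*)} .
\]
\end{lemm}

\begin{proof}
We assign a cube to each pair $v\ne v_*$ with $A^{-1}\le\la v\ra/\la v_*\ra\le A$. Let $V$ satisfy $V\le\la v\ra<2V$, let $j\ge0$ be the smallest integer with $r\ge2^{-j}V$, and let $c(v,v_*)$ be the cube of $\cC_{j,V}$ that contains $v$. Then $r\sim\ell_c$ and $\la v_*\ra\sim V$. Let $c^*$ be the set of all $v_*$ that occur in a pair assigned to $c$. It lies within a distance $O(\ell_c)$ of $v_c$, and $\la v_*\ra\sim V$ on it. This gives the bounded overlap.

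Let $z_c\in\RR^4$ be a unit eigenvector of $S_c$ for $\lambda_c$, and put $T_c=\{v\in c:\ |z_c\cdot(1,\xi)|\le\delta\}$. If $T_c$ is not empty, the last three components of $z_c$ form a vector of length at least $3/8$. So $T_c$ lies in a slab of width $O(\delta\ell_c)$. By Chebyshev's inequality,
\begin{equation}\label{cheb}
\int_{c\setminus T_c}h\,dv\le\delta^{-2}\lambda_c .
\end{equation}

Let $P$ be the indicator function of the pairs with $v\in T_{c(v,v_*)}$. For fixed $v_*$ and $r=R$, only a bounded number of cubes occur, and they have $\ell_c\sim R$. A slab of width $d$ covers a fraction $O(d/R)$ of a sphere of radius $R$. Hence $[P]\lesssim\delta^s$, and by Lemma \ref{sphere} these pairs contribute $O(\delta^s(\cE+\cN))$.

For the remaining pairs we use \eqref{cheb} and H\"older's inequality in the form
\[
\ell_c^\gamma\int_{c^*}f_*\,dv_*\lesssim\ell_c^{\beta}\,\|f\|_{L^m(c^*)}\lesssim2^{-j\beta}\Lambda_c .\qedhere
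\]
\end{proof}

\begin{lemm}\label{sum}
Let $j\ge0$, $0\le i\le3$, and $0\le a_c\le1$ for $c\in\cC_j$. Then
\[
\sum_{c\in\cC_j}a_c|J(\phi_{c,i})|\lesssim2^{2sj}(\cE+\cN).
\]
If $\sum_ca_c^4\le1$, the factor $2^{2sj}$ can be replaced by $2^{(2s-1/2)^+j}$.
\end{lemm}

\begin{proof}
It suffices to consider finite sums. The left side equals $J(\phi)$ with $\phi=\sum\pm a_c\phi_{c,i}$ for suitable signs. Up to a constant factor, $\phi$ satisfies \eqref{test} with $\epsilon=2^{-j}/32$ and $\alpha=\sum a_c\one_{B_c}$. By \eqref{upper} and Lemma \ref{sphere}, we only have to estimate $[P]$ for
\[
P=\sum_ca_c\,(r/\ell_c)^{2s}\,\one_{B_c}(v).
\]
There are two bounds. First, $P\lesssim2^{2sj}(\sup_c a_c)(r/\la v\ra)^{2s}$, so that $[P]\lesssim2^{2sj}\sup_c a_c$. Second, $B_c$ covers a fraction $O(\ell_c^2/R^2)$ of a sphere of radius $R$, so that $[P]\lesssim(\sum_ca_c^{1/s})^s$.

The first bound gives the first assertion. Suppose that $\sum a_c^4\le1$. If $s\le1/4$, the second bound gives $[P]\lesssim1$. If $s>1/4$, we apply the first bound to the cubes with $a_c\le2^{-j/2}$ and the second to the others. For the latter, $\sum a_c^{1/s}\le2^{(4-1/s)j/2}$. Both parts are $O(2^{(2s-1/2)j})$.
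\end{proof}

\section{Propagation of weighted Lebesgue norms}\label{s4}

The following estimate is the core of Theorem \ref{Theorem1}. It uses neither the conservation laws nor a lower bound on $f$.

\begin{theo}\label{Ln}
Assume \eqref{kernel}, \eqref{serrin}, $\beta>0$ and $\beta p>\mu$. For $2\le n<\infty$ and $k\ge9$ there is a constant $C=C(n,k,m,p,B)$ such that every classical solution satisfies
\[
\|\la v\ra^kf(t)\|_{L^n_{x,v}}\le\|\la v\ra^kf_0\|_{L^n_{x,v}}\exp\Big\{C\Big(1+t+\int_0^t\|\Lambda(t')\|_{L^p}^q\,dt'\Big)\Big\}.
\]
\end{theo}

\begin{proof}
Let $I=[t_0,t_1]\subset[0,T)$ with $|I|\le1$, and put
\[
Y(t)=\iint h\,dvdx,\qquad \cB=\sup_IY+\int_I\int_{\TT^3}(\cE+\cN)\,dxdt,\qquad N=\|\Lambda\|_{L^q(I;L^p)} .
\]
These quantities are finite, and we may assume $N>0$. Since $Y'=\int J(1)\,dx$, Proposition \ref{coercive} and Lemma \ref{decomp} give
\begin{equation}\label{energy}
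\cB\lesssim Y(t_0)+\delta^s\cB+\delta^{-2}\sum_{j\ge0}2^{-j\beta}G_j,\qquad
G_j=\sum_{c\in\cC_j}\int_I\int_{\TT^3}\Lambda_c\lambda_c\,dxdt .
\end{equation}
We claim that
\begin{equation}\label{Gj}
G_j\lesssim2^{j\mu/p}N\cB .
\end{equation}

Note that $\Lambda_c\le\Lambda$ and $\sum_{c\in\cC_j}\int\lambda_c\,dx\lesssim\sum_{c\in\cC_j} M_c\lesssim Y$. This proves \eqref{Gj} for $p=\infty$. Let $p<\infty$. For a parameter $\kappa>0$, set
\[
\tau(t)=\kappa N^{1-q}\|\Lambda(t)\|_{L^p}^q,\qquad \Omega=\{(t,x)\in I\times\TT^3:\ \Lambda(t,x)>\tau(t)\}.
\]
As $\int_I\tau\,dt=\kappa N$, the complement of $\Omega$ contributes $O(\kappa N\cB)$ to $G_j$. Since $q=p/(p-3)$ and $p\ge4$,
\[
\iint_\Omega\Lambda^4\,dxdt\le\int_I\tau^{4-p}\|\Lambda\|_{L^p}^p\,dt=\kappa^{4-p}N^4 ,
\]
where times with $\Lambda(t)=0$ are left out. Let $a_c=\|\Lambda_c\|_{L^4(\Omega)}$. Then $a_c\le\kappa^{1-p/4}N$. If $m\le4$, the bounded overlap of the sets $c^*$ gives $\sum_c\Lambda_c^4\lesssim\Lambda^4$, and therefore also $(\sum_ca_c^4)^{1/4}\lesssim\kappa^{1-p/4}N$.

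By H\"older's inequality and Lemma \ref{cube}, the contribution of $\Omega$ is at most
\[
\sum_{c\in\cC_j}a_c\|\lambda_c\|_{L^{4/3}}\lesssim2^{3j/4}\sum_{c\in\cC_j}a_c\cB_c\lesssim2^{j\mu/4}\kappa^{1-p/4}N\cB .
\]
In the last inequality we applied Lemma \ref{sum} at each $(t,x)$, together with $\sum_cM_c\lesssim Y$ and the definition \eqref{mu} of $\mu$. The choice $\kappa=2^{j\mu/p}$ proves \eqref{Gj}.

As $\beta>\mu/p$, the series in \eqref{energy} is $O(N\cB)$. We fix $\delta$ small, and then find $N_0>0$ and $C_0$ such that $N\le N_0$ implies $\sup_IY\le C_0Y(t_0)$. Finally, $[0,t]$ can be divided into at most $1+t+N_0^{-q}\int_0^t\|\Lambda\|_{L^p}^qdt'$ intervals with $|I|\le1$ and $N\le N_0$.
\end{proof}

\section{Pointwise bounds and proof of the main theorem}\label{s5}

The constant in Theorem \ref{Ln} depends on $n$, so a further argument is needed to reach $L^\infty$. We use De Giorgi's method with a polynomial barrier, as in \cite{AMSY,OS}. The coefficients are not yet bounded and may vanish, so we again rely on Lemma \ref{cube} for the gain of integrability in $(t,x)$.

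The change of variables \eqref{cov}, applied to the gain term, gives the Carleman form
\begin{equation}\label{carleman}
\begin{gathered}
Q(f,u)=L_fu+c_b\,(f*|\cdot|^\gamma)\,u,\qquad c_b=\int b\,(c_\theta^{-3-\gamma}-1)\,d\sigma>0,\\
L_fu(v)=\iint Bf_*\,c_\theta^{-3-\gamma}\{u(\tilde v)-u(v)\}\,d\sigma dv_*,\qquad \tilde v=v+r\tan(\theta/2)\,e .
\end{gathered}
\end{equation}
Fix $n_0\ge2$ with $n_0>3/(3+\gamma)$, and let $F(t,x)=\|\la v\ra^8f\|_{L^{n_0}_v}$. Then $\int f_*(r^\gamma+r^{\gamma+2})dv_*\lesssim F\la v\ra^4$. We apply Taylor's formula, with $\EE e=0$ for the first bound below, and with \eqref{geom} and the weak form of $Q$ for the second:
\begin{equation}\label{crude}
\begin{gathered}
|L_fu|+|Q(f,u)|\lesssim F\la v\ra^4\|u\|_{W^{2,\infty}},\\
\Big|\int\phi\,L_fu\,dv\Big|\lesssim F\|\phi\|_{W^{2,\infty}}\int\la v\ra^4|u|\,dv .
\end{gathered}
\end{equation}

\begin{prop}\label{Linfty}
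Let $f$ be a classical solution on $[0,T)$, $T<\infty$. Suppose that $\sup_{t<T}\|\la v\ra^kf(t)\|_{L^n_{x,v}}<\infty$ for all $k$ and all $2\le n<\infty$. Then $\la v\ra^kf$ is bounded on $[0,T)\times\TT^3\times\RR^3$ for every $k\ge0$.
\end{prop}

\begin{proof}
By H\"older's inequality, every norm $\|\la v\ra^kf\|_{L^n_v}$, $1\le n<\infty$, has all its powers integrable on $[0,T)\times\TT^3$. This applies to $F$ and to $\tilde F=1+\|\la v\ra^{12}f\|_{L^{2n_0}_v}$.

Fix $k$, and take $L\ge1$ with $f_0\le L\la v\ra^{-k}$. The constants below do not depend on $L$. For $1\le z\le2$, put
\[
\psi=e^t\la v\ra^{-k},\qquad y_z=f/L-z\psi,\qquad u_z=y_z^+ .
\]
Then $u_z\le f$, $u_z(0)=0$, and $u_z^2$ is $C^{1,1}$ with compact support in $v$. Choose $C_0\ge1$ such that $|Q(f,\psi)|\le C_0e^tF\la v\ra^4$, and define subsets of $[0,T)\times\TT^3\times\RR^3$ by
\[
\cZ=\{C_0F\la v\ra^{k+4}\ge1\},\qquad \Omega_z=\cZ\cap\{u_z>0\}.
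\]
Outside $\cZ$ we have $Q(f,\psi)\le\psi$ and $F\la v\ra^4\le1$. We shall show that $|\Omega_z|\to0$ as $z\uparrow2$ if $L$ is large.

\smallskip\noindent
{\bf 1st step: energy estimate.} We omit the index $z$ on $u$ and $y$. We have $Xy=Q(f,y)+z(Q(f,\psi)-\psi)$ and $2uL_fy=L_f(u^2)-D$, where
\[
D(v)=\iint Bf_*c_\theta^{-3-\gamma}\big\{(u(\tilde v)-u(v))^2+2u(v)\,y^-(\tilde v)\big\}d\sigma dv_*\ge0
\]
and $y^-=\max\{-y,0\}$. Hence $X(u^2)=L_f(u^2)-\tilde D+G$, with
\[
\tilde D=D+2zu\,(\psi-Q(f,\psi))^+,\qquad G=2c_b(f*|\cdot|^\gamma)u^2+2zu\,(Q(f,\psi)-\psi)^+ .
\]
By the choice of $\cZ$,
\[
0\le G+F\la v\ra^4u^2\lesssim u^2+\one_{\Omega_z}F\la v\ra^4(f+f^2).
\]
Let $U$ be the integral of $F\la v\ra^4(f+f^2)$ over $\Omega_z$. H\"older's inequality gives
\begin{equation}\label{U}
U\le C_\kappa|\Omega_z|^{1-\kappa}\qquad\mbox{for every }0<\kappa\le1/2 .
\end{equation}
We integrate the equation for $u^2$, and use \eqref{crude} and Gronwall's lemma, to get
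\begin{equation}\label{DG1}
\sup_{t<T}\iint u^2\,dvdx+\iiint\tilde D\,dvdxdt\lesssim U .
\end{equation}
Going back to the equation, we also get $\iint|\int\phi X(u^2)dv|\,dxdt\lesssim\|\phi\|_{W^{2,\infty}}U$.

\smallskip\noindent
{\bf 2nd step: gain of integrability in $(t,x)$.} Let $z<z+\eta\le2$. Let $P$ be a large parameter. Below, $P^C$ denotes a power of $P$ whose exponent depends only on $k$, $n_0$, $\gamma$ and $s$, and we take $P\ge P_0$ so that these powers absorb constants. Put
\[
w=\eta P^{-k},\qquad \Omega'=\Omega_{z+\eta}\cap\{\la v\ra\le P,\ \tilde F\le P\},
\]
\[
\Sigma(t,x)=\{v:\ |v|\le P+1,\ u>w/2\}.
\]
On $\Omega'$ we have $u>w$. Since $\la v\ra^kf\ge1$ on $\Omega_{z+\eta}$, Chebyshev's inequality gives
\begin{equation}\label{tail}
|\Omega_{z+\eta}\setminus\Omega'|\le C_NP^{-N}\qquad\mbox{for every }N .
\end{equation}

Apply Lemma \ref{cube} to $H=u^2$ and to the cube $c$ with center $0$ and side $4P$. By the first step, $\|\lambda_c\|_{L^{4/3}}\lesssim U$. For a unit vector $a\in\RR^4$ and $\delta\le1/4$, the set $\{v\in c:|a\cdot(1,\xi)|\le\delta\}$ has measure $O(\delta P^3)$. Take $\delta$ to be a small multiple of $|\Sigma|P^{-3}$. Then half of $\Sigma$ lies outside this set, so $\lambda_c\gtrsim w^2P^{-6}|\Sigma|^3$. Therefore
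\begin{equation}\label{DG2}
\iint|\Sigma|^4\,dxdt\lesssim P^C\eta^{-3}U^{4/3}.
\end{equation}

\smallskip\noindent
{\bf 3rd step: gain of integrability in $v$.} We claim that there is $C_1$ with the following property. If $0<\tau\le P^{-C_1}$, $(t,x,v)\in\Omega'$ and $|\Sigma(t,x)|\le\tau$, then
\begin{equation}\label{DG3}
D(t,x,v)\ge P^{-C}w^2\tau^{-2s/3}.
\end{equation}
At such a point $F\gtrsim P^{-k-4}$ and $\tilde F\le P$. By interpolation, $F\le\rho^\vartheta\tilde F^{1-\vartheta}$ with $\vartheta=1/(2n_0-1)$. Hence $\rho\ge P^{-C}$. The mass of $f_*$ in $\{r<r_0\}$ is $O(Pr_0^{3/2})$, and its mass in $\{r>r_1\}$ is $O(P^2/r_1)$. So there are $r_0=P^{-C}$ and $r_1=P^C$ such that $\tilde f_*=f_*\one_{r_0\le r\le r_1}$ has mass $\tilde\rho\ge P^{-C}$.

In terms of the jump length $d=r\tan(\theta/2)\in(0,r]$, we have $B\sin\theta\,d\theta\sim r^{\gamma+2s}d^{-1-2s}\,\mathrm dd$. Let $\Sigma_d=\{e\in\Sp^2:v+de\in\Sigma\}$. If $d\le r_0$ and $e\notin\Sigma_d$, then $u(v)-u(v+de)\ge w/2$. Thus
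\[
D\ge P^{-C}w^2\int_0^{r_0}\Big(\tilde\rho-\int\tilde f_*\,\EE\one_{\Sigma_d}(e)\,dv_*\Big)\frac{\mathrm dd}{d^{1+2s}} .
\]
By the Cauchy--Schwarz inequality and rotation invariance,
\[
\int\tilde f_*\,\EE\one_{\Sigma_d}(e)\,dv_*\lesssim\|f\|_{L^2_v}\big(r_1^3|\Sigma_d|\big)^{1/2}.
\]
The left side is therefore at most $\tilde\rho/2$ whenever $|\Sigma_d|\le P^{-C_2}$, for a suitable $C_2$. Put $d_0=(2P^{C_2}\tau)^{1/3}$. Since $\int_0^\infty|\Sigma_d|d^2\,\mathrm dd\le\tau$, this condition holds on at least half of $[d_0,2d_0]$. If $C_1$ is large, then $2d_0\le r_0$, and \eqref{DG3} follows.

\smallskip\noindent
{\bf 4th step: iteration.} We split $\Omega'$ according to whether $|\Sigma|\le\tau$ or $|\Sigma|>\tau$. On the first part we use \eqref{DG1} and \eqref{DG3}. On the second, the section of $\Omega'$ at $(t,x)$ has measure at most $|\Sigma|\le\tau^{-3}|\Sigma|^4$, and we use \eqref{DG2}. Together with \eqref{tail}, this gives
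\[
|\Omega_{z+\eta}|\lesssim P^C\eta^{-3}\big(\tau^{2s/3}U+\tau^{-3}U^{4/3}\big)+C_NP^{-N}.
\]
Take $\tau=|\Omega_z|^{1/18}$, $P=|\Omega_z|^{-\kappa}$ and $N=2/\kappa$, where $\kappa>0$ is small and fixed. These choices are admissible when $|\Omega_z|$ is positive and sufficiently small. By \eqref{U},
\[
|\Omega_{z+\eta}|\lesssim\eta^{-3}|\Omega_z|^{1+s/30},
\]
which is trivial if $|\Omega_z|=0$. Moreover $|\Omega_1|\le|\{\la v\ra^kf>L\}|\lesssim L^{-1}$. For $L$ large and $z_i=2-2^{-i}$, it follows by induction that $|\Omega_{z_i}|$ tends to $0$ geometrically. Then \eqref{U} and \eqref{DG1} show that $u_2=0$, that is, $f\le2Le^t\la v\ra^{-k}$.
\end{proof}

It remains to exclude vacuum. The next lemma is a simple case of the self-generated lower bounds of \cite{HST1}. We include a proof that covers the whole range \eqref{kernel}.

\begin{lemm}\label{lower}
Let $f$ be a classical solution on $[0,T)$, $T<\infty$, with $F$ bounded and $\rho(0,\cdot)>0$. Then $\inf_{[0,T)\times\TT^3}\rho>0$.
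\end{lemm}

\begin{proof}
Let $t^*\in(0,T]$ be the supremum of the times $t<T$ such that $\rho>0$ on $[0,t]\times\TT^3$.

We first show that $f>0$ for $0<t<t^*$. Otherwise, for some such $t$ and some $x$, there is an open ball on which $f(t,x,\cdot)>0$ and whose boundary contains a zero $v$. At this minimum point $Xf=0$, so $L_ff(v)=0$ by \eqref{carleman}. Take $v_*$ in the ball and off the normal line through $v$, take $e\perp v-v_*$ pointing into the ball, and take $\theta$ small. Then $f_*f(\tilde v)>0$. Hence $L_ff(v)>0$, a contradiction.

Let $\zeta\in C_0^\infty(\{|v|<2\})$ satisfy $0\le\zeta\le1$ and $\zeta=1$ for $|v|\le1$. By \eqref{crude}, there is $K$ such that $|L_f\zeta|<K$ for all $(t,x)$ and $|v|\le2$. Choose $t_1\in(0,t^*)$ with $t^*-t_1<1/(4K)$, and choose $0<a<\min\{f(t_1,x,v):x\in\TT^3,\ |v|\le2\}$. We claim that
\[
f>a\,\{\zeta(v)-K(t-t_1)\}\qquad\mbox{for }t_1\le t<T .
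\]
A first contact point would have $t>t_1$ and $|v|<2$. At that point $Xf\le-aK$, whereas $Q(f,f)\ge L_ff\ge aL_f\zeta>-aK$. This proves the claim. So $f\ge a/2$ for $|v|\le1$, $t_1\le t\le t_1+1/(2K)$ and $t<T$. It follows that $t^*=T$ and that $\rho$ is bounded below on $[t_1,T)\times\TT^3$. On $[0,t_1]\times\TT^3$ it is bounded below by compactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem1}]
Part 1) is the case $m=1$ of part 2). Under \eqref{hyp2}, Theorem \ref{Ln} bounds all the norms $\|\la v\ra^kf(t)\|_{L^n_{x,v}}$, $2\le n<\infty$, uniformly on $[0,T)$. Proposition \ref{Linfty} gives the upper bounds in \eqref{concl}. In particular $F$ is bounded, and Lemma \ref{lower} gives the lower bound.

By \eqref{concl}, the mass density is bounded below, and the mass, energy and entropy densities are bounded above. If $0\le\gamma+2s\le2$, Theorem \ref{IS} shows that all derivatives of $f$ are bounded, with every polynomial weight, on $[T/2,T)\times\TT^3\times\RR^3$. Hence $f$ extends smoothly to $t=T$.
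\end{proof}

\end{document}
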